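\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tY}{\widetilde{Y}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Wild quotients and vanishing in large characteristic]
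{Wild quotient singularities and vanishing theorems in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove three results in every dimension $d$, for characteristics $p$ above
a bound depending only on $d$. First, a $\ZZ/p$-cover of a log canonical
variety which is \'etale in codimension one becomes \'etale on any log
resolution. This extends Yasuda's obstruction to log canonicity from linear
actions to actions on arbitrary normal varieties. Second,
Grauert--Riemenschneider vanishing holds in degree $d-2$ for such a
resolution. Third, $H^1(X,\cO_X(-L))=0$ for every ample Weil divisor $L$ on a
normal Fano or Calabi--Yau variety $X$. The proofs do not use the minimal
model program, and the third result needs no resolution of $X$.
\end{abstract}

\maketitle

\section{Introduction}

We work over an algebraically closed field $k$ of characteristic $p>0$. Let
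$G=\ZZ/p$ act on a normal quasi-projective variety $Y$ of dimension $d\ge2$,
freely in codimension one, and put $X:=Y/G$. We ask how much wild
ramification is compatible with $X$ being log canonical.

We first fix notation. A \emph{pair} $(X,\Delta)$ consists of a normal
variety and an effective $\QQ$-divisor such that $K_X+\Delta$ is
$\QQ$-Cartier. A \emph{log resolution} of $X$ is a proper birational
morphism $\pi\colon\tX\to X$ from a smooth variety whose exceptional locus is
a simple normal crossing divisor $E=\bigcup_iE_i$. We write $a_i$ for the
discrepancy of $E_i$ with respect to $(X,\Delta)$. When $X=Y/G$, the
extension $k(Y)/k(X)$ is given by an equation $z^p-z=g$. Its \emph{Swan
conductor} $\rho_i\ge0$ along $E_i$ is the least pole order along $E_i$ among
the functions $g-(h^p-h)$, $h\in k(X)$.

For linear actions the question has a complete answer.

\begin{thm}[Yasuda \cite{Yas}]\label{thm:linear}
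Let $V$ be a representation of $G$ with Jordan blocks of sizes
$d_1,\dots,d_l$, and suppose that $D_V:=\sum_jd_j(d_j-1)/2\ge2$. Then $V/G$
is terminal, canonical or log canonical exactly when $D_V>p$, $D_V\ge p$ or
$D_V\ge p-1$, respectively.
\end{thm}

This theorem produces terminal singularities that are not Cohen--Macaulay in
every characteristic. It also shows that, in a fixed dimension, these
quotients are not log canonical once $p$ is large. Totaro \cite{Tot} asked
whether such pathologies always disappear when $p$ is large compared with the
dimension. More precisely, he asked whether Fano varieties then satisfy
Kodaira vanishing, and whether klt singularities are then Cohen--Macaulay.

For singular varieties, uniform results of this kind have been obtained in
low dimension, by means of the minimal model program. Vanishing for Weil
divisors in large characteristic is due to Cascini, Tanaka and Witaszek
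\cite{CTW} for log del Pezzo surfaces, to Kawakami \cite{Kaw} for log
Calabi--Yau surfaces with standard coefficients, and to Jiang \cite{Jia} for
threefolds of Fano type. The surface results lead to the Cohen--Macaulay
property of klt threefolds \cite{HW,ABL} and to Grauert--Riemenschneider
theorems for log canonical threefolds \cite{Arv}. For a \emph{Cartier} divisor
$L$, the group $H^1(X,\cO_X(-L))$ can be studied in any dimension with
inseparable covers and bend-and-break, following Ekedahl and Koll\'ar
\cite[II.6]{Kol96}; see also \cite{KT}. That method relies on $L$ having
integral degree on curves, and it gives no uniform bound when the Cartier
index is unbounded.

Our main results hold in all dimensions and involve no bound on indices or
multiplicities. For every $d\ge2$ there are constants $p_0=p_0(d)$ and
$\epsilon=\epsilon(d)>0$ for which the following three theorems are true.

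\begin{thm}\label{thm:swan}
Suppose that $p>p_0$. Let $X=Y/G$ be as above, let $(X,\Delta)$ be a pair and
let $\pi\colon\tX\to X$ be a log resolution. Then either the normalization
$\tY$ of $\tX$ in $k(Y)$ is \'etale over $\tX$, or there is an index $i$ with
$\rho_i>0$ and
\[
a_i\le-1-\epsilon\rho_i.
\]
\end{thm}

\begin{thm}\label{thm:GR}
Suppose that $p>p_0$. Let $(X,\Delta)$ be a log canonical pair of dimension
$d\ge3$ and $\pi\colon\tX\to X$ a log resolution. Then
$R^{d-2}\pi_*\omega_{\tX}=0$, and
$H^2_x(\cO_X)\cong H^0_x(R^1\pi_*\cO_{\tX})$ for every closed point $x\in X$.
\end{thm}

\begin{thm}\label{thm:kodaira}
Suppose that $p>p_0$. Let $X$ be a normal projective variety of dimension $d$
and $L$ an ample $\QQ$-Cartier Weil divisor. Suppose that $tL-K_X$ is
$\QQ$-linearly equivalent to an effective $\QQ$-divisor for some rational
number $t<\epsilon p$. Then
\[
H^1(X,\cO_X(-L))=0.
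\]
\end{thm}

The hypothesis of Theorem \ref{thm:kodaira} holds whenever $-K_X$ is
pseudo-effective. Thus the degree one case of Totaro's first question has an
affirmative answer for all normal Fano varieties, and likewise for
Calabi--Yau varieties, whatever their singularities. Theorem \ref{thm:swan}
has the following consequence.

\begin{cor}\label{cor:tame}
In the setting of Theorem \ref{thm:swan}, suppose that $(X,\Delta)$ is log
canonical. Then $\tY$ is smooth and $G$ acts freely on it. Every divisor over
$Y$ has the same discrepancy, with respect to the pullback of $(X,\Delta)$,
as its image over $X$. No smooth point of $Y$ is fixed by $G$.
\end{cor}

By Theorem \ref{thm:linear}, log canonical quotients with smooth fixed points
do exist when $3\le d\le p\le1+d(d-1)/2$. Singular fixed points occur for
every $p$: take a cone over an ordinary elliptic curve, with $G$ acting by a
translation.

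We do not settle Totaro's questions in full. Kodaira vanishing in higher
degrees and the Cohen--Macaulay property are not proved here. Theorem
\ref{thm:GR} only shows that the depth at a closed point is at least three if
$R^1\pi_*\cO_{\tX}=0$. The first two theorems concern a given log resolution,
whose existence is not known in general for $d\ge4$. The constant $p_0$ is not
explicit.

All three theorems follow from one statement about graded rings, Proposition
\ref{prop:main}. We formulate it in Section \ref{sec:series}, prove it in
Section \ref{sec:main} and deduce the theorems in Section \ref{sec:proofs}.
Its proof finds a subvariety of bounded degree through the generic point and
restricts the problem to that subvariety. Several ingredients are adapted from
earlier work. Exact forms detecting the kernel of Frobenius go back to Tango
\cite{Tan}. The chain of base loci and the differentiation in the parameter
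direction follow Ein, K\"uchle and Lazarsfeld \cite{EKL}. Lemma
\ref{lem:restrict} is a form of Schwede's $F$-adjunction \cite{Sch}, and Lemma
\ref{lem:jets} is in the spirit of Musta\c{t}\u{a} and Schwede \cite{MS}.
Bounded families are lifted to characteristic zero as in \cite{CTW}.

\section{Frobenius contractions}\label{sec:series}

In this section $F$ is a finitely generated extension of $k$, and $K$ is a
finitely generated extension of $F$. The letter $q$ denotes a power of $p$
greater than one.

Let $S=\bigoplus_{m\ge0}S_m\chi^m\subset K[\chi]$ be a graded $F$-subalgebra,
with $S_m\subset K$, and put $S_m=0$ for $m<0$. A degree $m$ is
\emph{birational} if the ratios of nonzero elements of $S_m$ generate $K$ over
$F$. We call $S$ a \emph{series in $K/F$} if all large $m$ are birational. We
do not assume that $S$ is finitely generated or that $S_m$ has finite
dimension. For a discrete valuation $u$ of $K/F$, we put
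\[
\ell(u):=\sup\{-u(s)/m\mid m>0,\ 0\ne s\in S_m\}\in\RR\cup\{\infty\}.
\]

An additive map $\phi\colon K\to K$ is \emph{$q^{-1}$-linear} if
$\phi(f^qf')=f\phi(f')$. A \emph{contraction} of $S$ is a nonzero
$q^{-1}$-linear map $\phi$ together with an integer $b$ such that
\[
\phi(S_{qm-b})\subset S_m\qquad(m\in\ZZ).
\]
Its \emph{defect} is $a:=b/(q-1)$. The iterates of $\phi$ are contractions of
the same defect, so we may always take $q$ as large as we like.

A \emph{Tango function of weight $\rho$}, where $\rho$ is a positive multiple
of $p$, is an element $g\in K\setminus K^p$ with the following property. For
every discrete valuation $u$ of $K/F$ that is nonnegative on $S_0$, there is
$h\in K$ such that
\begin{equation}\label{eq:tango}
u(g-h^p)\ge\rho\,\ell(u).
\end{equation}
In particular $\ell(u)$ is then finite.

\begin{prop}\label{prop:main}
For every $n\ge1$ there are constants $p_1(n)$ and $\epsilon_1(n)>0$ with the
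following property. Suppose that $p>p_1(n)$ and that $K/k$ has transcendence
degree $n$. Let $S$ be a series in $K/k$ such that $S_0$ has transcendence
degree less than $n$. If $S$ has a Tango function of weight $\rho$, then every
contraction of $S$ has defect greater than $\epsilon_1(n)\rho$.
\end{prop}

The rest of this section contains the lemmas needed for the proof. We recall
some standard facts; see \cite{BS}. On a normal variety with function field
$K$, a nonzero $q^{-1}$-linear map $\phi$ corresponds to a rational section of
$\omega^{1-q}$. Here $\omega$ is the determinant of the sheaf of differentials
over $k$, which is isomorphic to the canonical sheaf over $F$. Let
$\Delta_\phi$ be the divisor of this section divided by $q-1$. It is
$\QQ$-linearly equivalent to the anticanonical divisor, it is unchanged when
$\phi$ is iterated, and it transforms by crepant pullback under birational
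morphisms. The map $\phi$ preserves the structure sheaf if and only if
$\Delta_\phi\ge0$. Let $\cO$ be the local ring of a prime divisor, $t$ a
uniformizer and $c$ the coefficient of the divisor in $\Delta_\phi$. Then
\begin{equation}\label{eq:local}
\phi(t^j\cO)=t^{\lfloor(j+(q-1)c)/q\rfloor}\cO.
\end{equation}
We also use the following evident implication:
\begin{equation}\label{eq:dg}
g-h^p\in t^j\cO\ \Longrightarrow\
dg\in t^j\Omega_{\cO/k}(\log t),\ \text{ and }\
dg\in t^j\Omega_{\cO/k}\text{ if }p\mid j.
\end{equation}

\begin{lem}\label{lem:base}
Let $S$ be a series in $K/F$ with a contraction of defect $a$. Let
$s_0,\dots,s_c\in S_\lambda$ with $s_0\ne0$, put $y_i=s_i/s_0$ and
$F'=F(y_1,\dots,y_c)$. Then the series $F'S$ in $K/F'$ has a contraction of
defect $a+c\lambda$.
\end{lem}

\begin{proof}
The field $F'$ is spanned over $F'^q$ by the elements $\gamma y^\alpha$ with
$\gamma\in F$ and $0\le\alpha_i<q$. Since
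$\gamma y^\alpha s_0^{c(q-1)}\in S_{c(q-1)\lambda}$, the map
$f\mapsto\phi(s_0^{c(q-1)}f)$ is the required contraction.
\end{proof}

Suppose that $K/F$ has transcendence degree one, and let $C$ be its regular
projective model. For a closed point $P\in C$ we write $\ell(P)=\ell(\ord_P)$.
We put $\deg\ell:=\sum_P\ell(P)\deg P\in(0,\infty]$, degrees being taken over
$F$. If $\ell(P)$ is finite, we denote by $e_P\in\ZZ_{>0}\cup\{\infty\}$ its
order in $\RR/\ZZ$. If $\lambda>0$ is a birational degree, then
\begin{equation}\label{eq:genus}
-\deg K_C\le2\dim_FH^0(\cO_C)\le2\lambda\deg\ell.
\end{equation}
Indeed, some ratio $s/s_0$ of elements of $S_\lambda$ is nonconstant. Its
polar divisor is at most $\dv(s_0)+\lambda\ell$, and has degree a positive
multiple of $\dim_FH^0(\cO_C)$.

\begin{lem}\label{lem:curve}
Let $S$ be a series on the curve $C$, with a contraction $\phi$ of defect $a$.
\begin{enumerate}
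\item If $\ell(P)<\infty$, then the coefficient $c_P$ of $P$ in $\Delta_\phi$
satisfies
\[
c_P+a\ell(P)\ge1-1/e_P.
\]
In particular, $\deg K_C+\sum_P(1-1/e_P)\deg P\le a\deg\ell$ if
$\deg\ell<\infty$.
\item Suppose that $K=F(x_1,\dots,x_\nu)$ with $x_i=s_i/s_0$ and
$s_0,\dots,s_\nu\in S_\lambda$. Then for every integer $m>a+\nu\lambda$,
\[
(m-a-\nu\lambda)\deg\ell\le\dim_FS_m.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $V\subset S_j$, $j>0$, be a finite-dimensional subspace whose ratios
generate $K$, and put $\ell_V:=-\frac1j\min_{0\ne s\in V}\dv(s)$. These
$\QQ$-divisors have positive degree and form a directed family with supremum
$\ell$. The curve $C$ is the normalization of its image under the linear
system $V$. Hence, for large $i$, the space $V^i$ contains all sections of
$ij\ell_V$ that vanish along the conductor. Multiplying by finitely many fixed
elements of $S$, we find a divisor $Z_V$ such that
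\begin{equation}\label{eq:complete}
S_M\supset H^0(C,\lfloor M\ell_V\rfloor-Z_V)\qquad(M\gg0).
\end{equation}

(1) Take $m$ so large that $(m-a)\deg\ell_V>\deg P$ for one $V$, and hence for
all larger members of the family. Let $q\to\infty$ and put $M=qm-a(q-1)$. Let
$w=M\ell_V(P)+O(1)$ be the coefficient of $P$ in $\lfloor M\ell_V\rfloor-Z_V$.
By Riemann--Roch, the right side of \eqref{eq:complete} maps onto
$t^{-w}\cO_P/t^{q-w}\cO_P$. Since $\phi(S_M)\subset S_m$, we get
\[
\phi(t^{-w}\cO_P)\subset t^{-\lfloor m\ell(P)\rfloor}\cO_P+t\,\phi(t^{-w}\cO_P).
\]
By Nakayama's lemma we can drop the last term. Then \eqref{eq:local} gives
$((q-1)c_P-w)/q\ge-\lfloor m\ell(P)\rfloor$. Passing to the limit in $q$ and
then to the supremum in $V$, we obtain
\[
c_P+a\ell(P)\ge m\ell(P)-\lfloor m\ell(P)\rfloor.
\]
The supremum of the right side over large $m$ is $1-1/e_P$. The second
assertion follows because $\deg\Delta_\phi=-\deg K_C$.

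(2) Choose a basis of $K$ over $K^q$ consisting of elements
$\beta=\gamma x^\alpha$ with $\gamma\in F$ and $0\le\alpha_i<q$. It has
$q[F:F^q]$ members. For $M=qm-(a+\nu\lambda)(q-1)$, consider
\[
S_M\to\bigoplus_\beta S_m,\qquad
s\mapsto\bigl(\phi(\beta s_0^{\nu(q-1)}s)\bigr)_\beta.
\]
This map is injective because $\phi\ne0$, and it carries the $F^q$-structure
of the source to the $F$-structure of the target. Thus
$\dim_FS_M\le q\dim_FS_m$. By \eqref{eq:complete},
$\dim_FS_M\ge M\deg\ell_V-O(1)$. Let $q\to\infty$ and take the supremum in $V$.
\end{proof}

For the next two lemmas, $S$ is a series in $K/k$, the transcendence degree of
$K/k$ is $n\ge1$, and $\phi$ is a contraction of $S$ of defect $a$. Let $F$ be
a second copy of $K$, and let $(R,\fm)$ be the localization of $F\otimes_kK$
at the kernel of multiplication. This is a regular local ring of dimension
$n$, and both $F$ and $K$ map isomorphically onto its residue field. We put
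\[
\Lambda(m,j):=(F\otimes S_m)\cap\fm^j.
\]
These are the sections of degree $m$ with multiplicity at least $j$ at the
generic point.

\begin{lem}\label{lem:restrict}
Let $\fp\subset R$ be a prime of height $c$ which is minimal over the ideal
generated by a subspace $\Lambda\subset F\otimes S_m$. Suppose that
$\Lambda\subset\fp^jR_\fp$ with $j\ge1$. Let $K'$ be the residue field of $\fp$
and $S'$ the image of $F\otimes S$ in $K'[\chi]$. Then, for every $\eta>0$, the
series $S'$ in $K'/F$ has a contraction of defect at most $a+cm/j+\eta$.
\end{lem}

\begin{proof}
Since $k$ is perfect, $\Phi:=\phi\otimes\phi$ is well defined on
$F\otimes_kK$, and it extends to $R_\fp$. The pairing $(f,f')\mapsto\Phi(ff')$
is perfect, being a tensor product of perfect pairings. Hence, writing $\fp$
also for $\fp R_\fp$, we have $\Phi(fR_\fp)\subset\fp$ if and only if
$f\in\fp^{[q]}$.

Fix generators of $\fp$ lying in some $F\otimes S_{m'}$, and an integer $w$
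with $\fp^w\subset\Lambda R_\fp$. Starting from $1$, multiply by elements of
$\Lambda$ as long as the product can be kept outside $\fp^{[q]}$. Since
$\fp^{c(q-1)+1}\subset\fp^{[q]}$, this takes at most $c(q-1)/j$ steps. Continue
in the same way with the generators of $\fp$, which takes at most $w$ further
steps. We obtain a homogeneous element $f$ of $F\otimes S$, of degree at most
$c(q-1)m/j+wm'$, with $f\notin\fp^{[q]}$ and $f\fp\subset\fp^{[q]}$. The map
$\Phi(f\,\cdot\,)$ preserves $\fp$ and induces a nonzero map on $K'$. This is a
contraction of $S'$ of defect at most $a+cm/j+wm'/(q-1)$. Take $q$ large.
\end{proof}

\begin{lem}\label{lem:jets}
Let $\lambda$ be the least birational degree of $S$. Suppose that
$\lambda\ge16n$ and $a\le\lambda/(16n)$. If $m>0$ and $j>8n(n+1)m/\lambda$, then
the ideal generated by $\Lambda(m,j)$ is not $\fm$-primary.
\end{lem}

\begin{proof}
Suppose that this ideal $\fq$ is $\fm$-primary. Nonzero elements of $K$ are
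units of $R$, and $F\otimes S_{m_0}$ maps onto $R/\fq$ for some $m_0$.
Multiplying by products of elements of $\Lambda(m,j)$, and by powers of a
nonzero element of $S_m$, we see that $F\otimes S_{m_0+im}$ maps onto
$R/\fq^i$, hence onto $R/\fm^{ij}$. So for all large $M$ the space
$F\otimes S_M$ maps onto $R/\fm^J$ with $J=jM/m-O(1)$. Equivalently,
\begin{equation}\label{eq:jets}
\text{no nonzero differential operator on $K$ of order $<J$ kills $S_M$.}
\end{equation}

Put $m_1=\lfloor\lambda/(4n)\rfloor$, so that $m_1-a\ge\lambda/(8n)$. We claim
that for every $m'\ge m_1$ the ratios from $S_{m'}$ contain a separating
transcendence basis of $K/k$. If not, then $S_{m'}$ is killed by a nonzero
differential operator $\partial$ of order at most one. The nonzero $k$-linear
operator $f\mapsto(\partial\phi(f))^q$ then kills $S_M$ for $M=qm'-a(q-1)$. Its
double commutators with $q$-th powers vanish. It therefore comes from a
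functional on $R/(\fm^{[q]})^2$ and has order less than $(n+1)q$. But
$M\ge q\lambda/(8n)-O(1)$, so $J>(n+1)q$ for large $q$. This contradicts
\eqref{eq:jets} and proves the claim.

Choose such a basis $x_i=s_i/s_0$, $1\le i\le n$, with $s_i,s_0\in S_{m_1}$.
Let $K_1$ be the field generated by the ratios from $S_{\lambda-1}$. It
contains the $x_i$, because $S_{\lambda-1-m_1}\ne0$ by the claim. Fix
$0\ne\sigma\in S_{\lambda-1}$ and consider
\[
\Pi:=\{f\in K\mid\phi(x^\alpha f)\in\sigma K_1\text{ whenever }0\le\alpha_i<q\}.
\]
The $q^n$ monomials $x^\alpha$ form a basis of $K$ over $K^q$, and hence also
of $K_1$ over $K_1^q$. The map $f\mapsto(\phi(x^\alpha f))_\alpha$ is injective,
so $\Pi$ has dimension at most $q^n$ over $K_1^q$. Moreover $\Pi$ is stable
under multiplication by each $x_i$. It is thus a $K_1$-vector space of
dimension at most one.

Now $\Pi$ contains $s_0^{n(q-1)}S_M$ for $M=q(\lambda-1)-(a+nm_1)(q-1)$, and
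this $M$ tends to infinity with $q$. Since large degrees are birational,
$K_1=K$. This contradicts the minimality of $\lambda$.
\end{proof}

\begin{lem}\label{lem:bounded}
For positive integers $r,\delta$ there is a constant $p_2(r,\delta)$ with the
following property. Let $F$ be a field of characteristic $p>p_2$ and
$Z\subset\PP^{r+1}_F$ a hypersurface of degree at most $\delta$. Let $B$ be its
intersection with a hypersurface of degree at most $\delta$, and suppose that
$Z\setminus B$ is smooth over $F$ and dense in $Z$. Then there is a projective
morphism $W\to Z$, an isomorphism over $Z\setminus B$, such that:
\begin{enumerate}
\item $W$ is smooth over $F$, and the reduced preimage $D$ of $B$ is a simple
normal crossing divisor relative to $F$;
\item $H-\Theta$ is ample for some effective $\QQ$-divisor $\Theta$ supported
on $D$, where $H$ is the pullback of a hyperplane;
\item if $r\ge2$ and $A$ is an ample $\QQ$-divisor on $W$ whose fractional part
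is supported on $D$, then $H^0(W,\Omega_{W/F}(\log D)(-\lceil A\rceil))=0$.
\end{enumerate}
\end{lem}

\begin{proof}
The pairs $(Z,B)$ are parametrized by a constructible subset of a scheme of
finite type over $\ZZ$. Consider an integral locally closed subscheme in this
subset which dominates $\Spec\ZZ$. Hironaka's theorem gives (1) and (2) over
its generic point. These data spread out over a dense open subscheme that is
smooth over $\ZZ$. By noetherian induction, finitely many such strata cover
all pairs outside finitely many characteristics. Since the strata are smooth
over $\ZZ$, the resulting pairs $(W,D)_{\bar F}$ lift to the Witt vectors of
length two over $\bar F$.

For a smooth projective $r$-fold with a simple normal crossing divisor that
lifts in this way, and for $p>r$, Hara's theorem \cite[Cor.~3.8]{Har} and Serre
duality give $H^j(\Omega^i(\log D)(-\lceil A\rceil))=0$ for all $A$ as in (3) and
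all $i+j<r$. This proves (3).
\end{proof}

\section{Proof of Proposition \ref{prop:main}}\label{sec:main}

Let $g$ be a Tango function of weight $\rho$, and suppose that $S$ has a
contraction of defect $a\le\epsilon_1\rho$. We derive a contradiction when $p$
is large and $\epsilon_1$ is small in terms of $n$. Let $\lambda$ be the least
birational degree. It is positive by the assumption on $S_0$. By the primitive
element theorem, there are $s_0,\dots,s_{n+1}\in S_\lambda$ such that the
functions $x_i=s_i/s_0$ generate $K$ over $k$.

\subsection*{Step 1. The degree $\lambda$ is large}
Choose $n-1$ algebraically independent elements of $S_\lambda/s_0$ which
include a transcendence basis of $S_0$. Regard $K$ as the function field of a
curve $C$ over the field they generate. Inequality \eqref{eq:tango} applies at
every point of $C$. By Lemma \ref{lem:base}, the induced series on $C$ has a
contraction $\psi$ of defect $a+(n-1)\lambda$.

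Since $dg\ne0$, after renumbering the $x_i$ the form
\[
\theta:=dg\wedge(s_0^2dx_1)\wedge\dots\wedge(s_0^2dx_{n-1})
\]
is a nonzero rational section of $\omega_C$. At $P\in C$ we have
$s_0^2dx_i\in t^{-2\lfloor\lambda\ell(P)\rfloor}\Omega_{\cO_P/k}$. By
\eqref{eq:dg}, it follows that $\ord_P\theta\ge(\rho-2(n-1)\lambda)\ell(P)$ if
$e_P=1$. If $e_P>1$, the same bound holds after subtracting $1$. Lemma
\ref{lem:curve}(1) now gives
\[
\dv(\theta)+2\Delta_\psi\ge\bigl(\rho-2a-4(n-1)\lambda\bigr)\ell.
\]
The left side has degree $-\deg K_C$. If the factor on the right is positive,
then $\deg\ell$ is finite, and by \eqref{eq:genus} the factor is at most
$2\lambda$. In either case $\rho\le2a+4n\lambda$. For $\epsilon_1\le1/4$ we
conclude that
\begin{equation}\label{eq:scale}
\lambda\ge\frac{\rho}{8n}\ge\frac{p}{8n},\qquad a\le8n\epsilon_1\lambda.
\end{equation}
We may therefore assume that Lemma \ref{lem:jets} applies.

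\subsection*{Step 2. A subvariety through the generic point}
From now on $F$, $R$ and $\Lambda(m,j)$ are as in Lemmas \ref{lem:restrict} and
\ref{lem:jets}. For $0\le i\le n$, define constants depending only on $n$ by
\[
M_i=(3n+4)^i,\quad\mu_n=8n(n+1)+1,\quad N_i=(\mu_iM_i)^n,\quad
\mu_i=\mu_{i+1}+1000nN_{i+1}\ \ (i<n).
\]
Let $I_i\subset R$ be the ideal generated by
$\Lambda_i:=\Lambda(M_i\lambda,\mu_iM_i)$. Taking $(3n+4)$-th powers shows that
\begin{equation}\label{eq:chain}
\Lambda_i\subset\Lambda(M_i\lambda,\mu_{i+1}M_i)\subset\sqrt{I_{i+1}}.
\end{equation}
By Lemma \ref{lem:jets}, the ideal $I_n$ has a minimal prime $\fp_n\ne\fm$.
Choose successively primes $\fp_i\subset\fp_{i+1}$ minimal over $I_i$. These
$n+1$ primes have height less than $n$, so $\fp_i=\fp_{i+1}$ for some $i$. We
fix this $i$ and put $\fp:=\fp_i$ and $N:=N_{i+1}$.

Let $K'$ be the residue field of $\fp$ and $S'$ the image of $F\otimes S$. Then
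$K\subset K'=F(x_1,\dots,x_{n+1})$, and $K'/F$ has transcendence degree
$r\ge1$. Since $\Lambda_{i+1}\subset\fp$, we have
\begin{equation}\label{eq:hilbert}
\dim_FS'_{M_{i+1}\lambda}\le\dim_FR/\fm^{\mu_{i+1}M_{i+1}}\le N.
\end{equation}
In particular $S'_0$ is algebraic over $F$. From here on, $\ell$ refers to
$S'$. As $S'$ is spanned over $F$ by $S$, the value $\ell(u)$ can be computed
from $S$ and $u|_K$. Hence \eqref{eq:tango} holds for \emph{every} discrete
valuation $u$ of $K'/F$. (If $u|_K$ is trivial, take $h=0$.)

By Lemma \ref{lem:restrict} with $\Lambda=\Lambda_i$ and $j=1$, the series $S'$
has a contraction of defect at most $(nM_i+1)\lambda$. Take any $r-1$
$F$-linear combinations of the $x_j$ that are algebraically independent over
$F$. Adjoin them to $F$, and let $C$ be the curve with function field $K'$ over
the resulting field. We call it a \emph{coordinate curve}. By Lemma
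\ref{lem:base}, the induced series on $C$ has a contraction of defect at most
$n(M_i+1)\lambda$. Lemma \ref{lem:curve}(2), with $\nu=n+1$ and
$m=M_{i+1}\lambda$, together with \eqref{eq:hilbert} gives
\begin{equation}\label{eq:degree}
\lambda\deg\ell\le N\quad\text{on every coordinate curve.}
\end{equation}

Call a normalized discrete valuation $u$ of $K'/F$ \emph{bad} if
$\ell(u)\notin\ZZ$ or $u(s_0)+\lambda\ell(u)\ne0$. By Lemma \ref{lem:curve}(1),
\eqref{eq:genus} and \eqref{eq:degree}, the points of $C$ with $e_P>1$ have
total degree at most $2(M_{i+1}+2)N$. The remaining bad points have coefficient
at least one in the effective divisor $\dv(s_0)+\lambda\ell$, whose degree is at
most $N$. So on every coordinate curve,
\begin{equation}\label{eq:bad}
\sum_{P\text{ bad}}\deg P\le N':=(2M_{i+1}+5)N.
\end{equation}

\subsection*{Step 3. Bounded degree and separability}
Let $T\subset\Af^{n+1}_F$ be the variety with coordinate ring
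$F[x_1,\dots,x_{n+1}]\subset K'$. Choose $F$-linear combinations
$y_1,\dots,y_r$ of the $x_j$ defining a finite projection from the projective
closure of $T$ to $\PP^r_F$. Then $\deg T=[K':F(y_1,\dots,y_r)]$. This is the
degree of the function $y_r$ on the coordinate curve over
$F(y_1,\dots,y_{r-1})$, so $\deg T\le N$ by \eqref{eq:degree}. We assume that
$p>N$.

We claim that $K'/K$ is separable. The ring $R/\fp$ is the local ring of $T$ at
a rational point, so its multiplicity is at most $N$. It is also a $K$-algebra
with residue field $K$. Its multiplicity is therefore unchanged by base change
along a finite purely inseparable extension $K^*/K$. If $K'/K$ were not
separable, then for some $K^*$ the local Artinian ring $K'\otimes_KK^*$ would be
nonreduced. Its length would be a power of $p$ greater than one. By the
associativity formula the multiplicity would be divisible by $p$, which is
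impossible. The claim follows. In particular, $dg\ne0$ in $\Omega_{K'/k}$.

\subsection*{Step 4. The subvariety is a curve}
As $\deg T<p$, some $F$-linear combination $z$ of the $x_j$ generates $K'$ over
$F(y_1,\dots,y_r)$. Its minimal polynomial $f(y,z)$ has total degree $\deg T$,
and $f_z:=\partial f/\partial z$ is nonzero in $K'$. Let $Z\subset\PP^{r+1}_F$ be
the projective hypersurface defined by $f$.

Consider the bad prime divisors $\Gamma$ on the smooth affine variety
$\{f=0,\ f_z\ne0\}$. The closure of the image of $\Gamma$ in $\Af^r_F$ is defined
by an irreducible polynomial $Q_\Gamma(y)$. If $Q_\Gamma$ involves $y_j$, then
$\Gamma$ is a closed point of the coordinate curve given by the other $y$'s, and
this point has degree at least $\deg_{y_j}Q_\Gamma$. By \eqref{eq:bad}, there
are finitely many $\Gamma$, and $Q:=\prod_\Gamma Q_\Gamma$ has degree at most
$rN'$.

Let $B\subset Z$ be the union of the hyperplane section at infinity and the
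zero locus of $f_zQ$. Its defining equation has degree bounded in terms of $n$.
For large $p$, Lemma \ref{lem:bounded} gives $W$, $D$ and $\Theta$. Let $H$ be
the pullback of the hyperplane at infinity, and put
\[
A:=\frac{\rho}{\lambda}\bigl(H-\Theta-\dv(s_0)\bigr).
\]
This is an ample $\QQ$-divisor on $W$. The elements $s_0$, $s_0y_j$ and $s_0z$
lie in $S'_\lambda$, so the coefficient of any prime divisor $\Gamma$ in $A$ is
at most $\rho\ell(\Gamma)$. If $\Gamma\not\subset D$, then $\Gamma$ is not bad,
and the coefficient equals $\rho\ell(\Gamma)\in p\ZZ$. By \eqref{eq:tango} and
\eqref{eq:dg},
\[
0\ne dg\in H^0\bigl(W,\Omega_{W/k}(\log D)(-\lceil A\rceil)\bigr).
\]
We have $H^0(W,\cO_W(-\lceil A\rceil))=0$ and an exact sequence
\[
0\to\Omega_{F/k}\otimes_F\cO_W\to\Omega_{W/k}(\log D)\to\Omega_{W/F}(\log D)\to0.
\]
So $dg$ gives a nonzero section of $\Omega_{W/F}(\log D)(-\lceil A\rceil)$. By
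Lemma \ref{lem:bounded}(3), this forces $r=1$.

\subsection*{Step 5. The case of a curve}
Now $C=W$ is a smooth curve over $F$, and $dg$ is a nonzero rational section of
$\Omega_{C/F}$. Put $e'_P=e_P$ if $e_P$ is finite and prime to $p$, and
$e'_P=\infty$ otherwise. We claim that
\[
\ord_P(dg)\ge\rho\ell(P)-(1-1/e'_P).
\]
For $e'_P=\infty$ this is immediate from \eqref{eq:dg}. Otherwise, either
$\rho\ell(P)$ is an integer, necessarily divisible by $p$, or
$\lceil\rho\ell(P)\rceil\ge\rho\ell(P)+1/e_P$. In both cases the claim follows
from \eqref{eq:dg}.

Summing over $P$ shows that $\deg K_C+\sum_P(1-1/e'_P)\deg P>0$. After division
by $\dim_FH^0(\cO_C)$, this number has the form $2\gamma-2+\sum_j(1-1/b_j)$ with
$\gamma\in\ZZ_{\ge0}$ and $b_j\in\ZZ_{>0}\cup\{\infty\}$. A positive number of
this form is at least $1/42$. For $p>100N'$ we obtain from \eqref{eq:bad} that
\begin{equation}\label{eq:hurwitz}
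\deg K_C+\sum_P(1-1/e_P)\deg P\ge\frac1{42}-\frac{N'}p>\frac1{100}.
\end{equation}

We contradict this by improving the contraction of $S'$. Put
$j=(\mu_i-\mu_{i+1})M_i$ and assume that $p>j$. Derivations of $F/k$ act on
$F\otimes K$ through the first factor. They preserve each $F\otimes S_m$ and
lower the $\fm$-adic order by at most one. By \eqref{eq:chain}, applying at most
$j$ of them to an element of $\Lambda_i$ gives an element of $\fp$. These
derivations generate the $R_\fp$-module of $K$-derivations of $R_\fp$, so the
same holds for arbitrary $K$-derivations.

Since $K'/K$ is separable, there are $K$-derivations of $R_\fp$ that are dual,
modulo $\fp$, to a regular system of parameters. An element of $R_\fp$ of order
$j'<p$ is sent to a unit by a suitable product of $j'$ of them. It follows that
$\Lambda_i\subset\fp^jR_\fp$. By Lemma \ref{lem:restrict}, for every $\eta>0$ the
series $S'$ has a contraction of defect
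\[
a'\le a+\frac{n\lambda}{\mu_i-\mu_{i+1}}+\eta=a+\frac{\lambda}{1000N}+\eta.
\]
By \eqref{eq:scale} we have $a\le\lambda/(1000N)$ if $\epsilon_1$ is small in
terms of $n$. So we can arrange that $a'\le3\lambda/(1000N)$. By Lemma
\ref{lem:curve}(1) and \eqref{eq:degree}, the left side of \eqref{eq:hurwitz} is
then at most $3/1000$. This contradiction proves Proposition \ref{prop:main}.
\qed

\section{Proof of Theorems \ref{thm:swan}, \ref{thm:GR} and
\ref{thm:kodaira}}\label{sec:proofs}

We put $p_0=\max\{p_1(d-1),p_1(d)\}$ and
$\epsilon=\min\{\epsilon_1(d-1),\epsilon_1(d)\}$, and assume that $p>p_0$.

Let $(X,\Delta)$ be a pair of dimension $d$ and $\pi\colon\tX\to X$ a log
resolution. Let $\cP:=\cO_{\tX}(*E)/\cO_{\tX}$ be the sheaf of polar parts along
$E$. We denote by $\wp$ either of the maps $h\mapsto h^p$ and $h\mapsto h^p-h$.
Both are injective on $\cP$, so there is an exact sequence of Zariski sheaves
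\begin{equation}\label{eq:polar}
0\to\cP\xrightarrow{\ \wp\ }\cP\to\cQ\to0.
\end{equation}
For a global section $\tau$ of $\cQ$, let $\rho_i\ge0$ be the least pole order
along $E_i$ of a function representing $\tau$ at the generic point of $E_i$.

\begin{lem}\label{lem:rep}
At every point $x\in\tX$, the section $\tau$ has a representative with pole
order at most $\rho_i$ along each $E_i$ through $x$.
\end{lem}

\begin{proof}
This is the usual reduction of an Artin--Schreier equation. Let $t_i$ be local
equations of the $E_i$, and let $g$ be a representative with pole orders
$j_i\ge0$. Suppose that $j_1>\rho_1$. Then $p\mid j_1$ and
$(gt_1^{j_1})|_{E_1}=\bar h^p$ for some $\bar h\in k(E_1)$. The function
$\bar h\prod_{i\ne1}t_i^{\lfloor j_i/p\rfloor}$ on $E_1$ is regular at $x$, so it
lifts to some $h_0\in\cO_{\tX,x}$. Put
$h=h_0t_1^{-j_1/p}\prod_{i\ne1}t_i^{-\lfloor j_i/p\rfloor}$. Replacing $g$ by
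$g-\wp(h)$ lowers $j_1$ and raises no other $j_i$. We conclude by induction.
\end{proof}

\begin{prop}\label{prop:polar}
If $\tau\ne0$, then there is an index $i$ with $\rho_i>0$ and
$a_i\le-1-\epsilon\rho_i$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:rep}, the set $I=\{i\mid\rho_i>0\}$ is nonempty. We shrink $X$
around a point of some $\pi(E_i)$, $i\in I$, so that $X$ is affine and
$w(K_X+\Delta)\sim0$ for an integer $w>0$ with $w\Delta$ integral. Put
$R=\cO(X)$ and $v_i=\ord_{E_i}/\rho_i$ for $i\in I$. Choose a minimal subset
$J\subset I$ such that $\min_{i\in J}v_i=\min_{i\in I}v_i$ on $R$.

Fix effective divisors $B_c\sim-cK_X$ for $0\le c<w$. Given $q$, write
$q-1=ww'+c$ with $0\le c<w$. The divisor $ww'\Delta+B_c\sim(1-q)K_X$ defines a
nonzero $q^{-1}$-linear map $\phi\colon R\to R$. Let $A_i$ be the log
discrepancy of $E_i$ with respect to $(X,\Delta_\phi)$. Then $A_i\to a_i+1$ as
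$q\to\infty$. Choose $o\in J$ for which $A_o/\rho_o$ is largest. It suffices to
show that
\begin{equation}\label{eq:goal}
-A_o>\epsilon\rho_o,
\end{equation}
because some index $o$ occurs for infinitely many $q$.

Put $K=k(E_o)$ and $\rho=\rho_o$. Let $\cO$ be the local ring of $\tX$ at the
generic point of $E_o$, and $t$ a uniformizer. A bar will denote the residue
class in $K$. Define
\[
S_m:=\{\overline{ft^{-m}}\mid f\in R,\ v_i(f)\ge m/\rho\text{ for all }i\in I\}.
\]
We verify the hypotheses of Proposition \ref{prop:main} with $n=d-1$.

\emph{The series.} The ring $S_0$ is the coordinate ring of $\pi(E_o)$, which
has dimension at most $d-2$. By the minimality of $J$, there is a nonzero
$f_0\in R$ with $v_o(f_0)<v_i(f_0)$ for all $i\in J\setminus\{o\}$. For any nonzero
$f\in R$ and large $j$, the minimum of the $v_i(f_0^jf)$ is attained at $i=o$. So
the leading term of $f_0^jf$ along $E_o$ belongs to $S$. Thus every homogeneous
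element of $K[\chi^{\pm1}]$ is a ratio of homogeneous elements of $S$, and $S$ is
a series in $K/k$.

\emph{The contraction.} Put $b=-(q-1)A_o$. By \eqref{eq:local} we have
$\phi(t^{-b}\cO)=\cO$ and $\phi(t^{1-b}\cO)=t\cO$. Hence
$\bar f\mapsto\overline{\phi(t^{-b}f)}$ is a well-defined nonzero $q^{-1}$-linear
map $\bar\phi$ on $K$. Let $f\in R$ satisfy $v_i(f)\ge(qm-b)/\rho$ for all $i\in I$.
For $i\in J$, formula \eqref{eq:local} and the choice of $o$ give
\[
v_i(\phi(f))\ge\frac1q\Bigl(v_i(f)-(q-1)\frac{A_i}{\rho_i}\Bigr)
\ge\frac1q\Bigl(\frac{qm-b}{\rho}+\frac b\rho\Bigr)=\frac m\rho.
\]
As $\phi(f)\in R$, the same bound holds for all $i\in I$. Therefore
$\bar\phi(S_{qm-b})\subset S_m$, and $\bar\phi$ is a contraction of defect $-A_o$.

\emph{The Tango function.} Let $g_0$ represent $\tau$ at the generic point of
$E_o$, with pole order $\rho$, and put $g=\overline{g_0t^\rho}\in K^\times$. Let $u$
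be a discrete valuation of $K/k$ that is nonnegative on $S_0$. Since $\pi$ is
proper, $u$ has a center $x\in E_o$. Take a representative $g_x$ as in Lemma
\ref{lem:rep}. As $g_0-g_x\in\cO+\wp(k(X))$, we have
$\overline{g_xt^\rho}=g-h^p$ for some $h\in K$, and $h=0$ if $p\nmid\rho$.

If $f\in R$ represents a nonzero element $s\in S_m$ with $m>0$, then
$g_x^mf^\rho$ has no pole along any $E_i$ through $x$. It is therefore regular at
$x$. Restricting it to $E_o$, we get $m\,u(g-h^p)+\rho\,u(s)\ge0$. This is
inequality \eqref{eq:tango}.

Suppose that $p\nmid\rho$. Regard $K$ as the function field of a curve over a
field containing $S_0$. On this curve $\dv(g)\ge\rho\ell$, which is impossible
because $\deg\ell>0$. So $p\mid\rho$, and then $g\notin K^p$ by the minimality of
$\rho$. Hence $g$ is a Tango function of weight $\rho$. Proposition
\ref{prop:main} gives \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:swan} and Corollary \ref{cor:tame}]
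Take $\wp(h)=h^p-h$. By purity, $\tY\to\tX$ is \'etale outside $E$. For an affine
open subset $U\subset\tX$, it is given over $U\setminus E$ by $z^p-z=g_U$ with
$g_U\in\cO(U\setminus E)$. The $g_U$ define a section $\tau$ of $\cQ$, and the
associated numbers $\rho_i$ are the Swan conductors. If $\tau=0$, the $g_U$ can
locally be chosen regular, and $\tY\to\tX$ is \'etale. Otherwise Proposition
\ref{prop:polar} applies. This proves the theorem.

If $(X,\Delta)$ is log canonical, then $\tY\to\tX$ must be \'etale. This gives the
assertions of the corollary about $\tY$ and about discrepancies. Suppose that
$G$ fixes a smooth closed point of $Y$. Then $G$ stabilizes a complete flag of
linear subspaces in the exceptional divisor of the blowup of this point. The
flag defines a $G$-invariant valuation with residue field $k$. Its center on
$\tY$ is a fixed closed point, which is a contradiction.
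\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:GR}]
Proposition \ref{prop:polar}, applied to open subsets of $X$, shows that
$\pi_*\cQ=0$ for both choices of $\wp$. In particular every section of $\pi_*\cP$
is a $p$-th power of another section, hence a $q$-th power for all $q$.
Considering pole orders, we get $\pi_*\cP=0$.

Let $x\in\pi(E)$ be a point with $\dim\cO_{X,x}=c$. Base change $\tX$ to
$\Spec\cO_{X,x}$ and let $Z\subset E$ be the closed fiber. The sheaf
$\cO_{\tX}(*E)$ has no cohomology with supports in $Z$, so
$H^j_Z(\cO_{\tX})=H^{j-1}_Z(\cP)$. By duality \cite[p.~188]{Lip}, this group is the
Matlis dual of $(R^{c-j}\pi_*\omega_{\tX})_x$. It vanishes for $j=1$, since
$\pi_*\cP=0$.

Suppose that $x$ is a generic point of the support of
$R^{d-2}\pi_*\omega_{\tX}$. As $\dim Z\le c-1$, we have $c\ge d-1$. The vanishing
for $j=1$ excludes $c=d-1$. So $x$ is closed, and $H^1_Z(\cP)$ is a nonzero
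finite-dimensional $k$-vector space. By \eqref{eq:polar} and $H^0_Z(\cQ)=0$, both
maps $\wp$ are injective on it. Thus Frobenius acts injectively and has no
nonzero fixed vector. This is impossible over an algebraically closed field.
Hence $R^{d-2}\pi_*\omega_{\tX}=0$.

For a closed point $x\in\pi(E)$ we now have
$H^1_Z(\cO_{\tX})=H^2_Z(\cO_{\tX})=0$. The Leray spectral sequence gives
$H^0_x(R^1\pi_*\cO_{\tX})\cong H^2_x(\cO_X)$. At the other closed points both sides
are zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kodaira}]
Put $K=k(X)$ and $S_m=H^0(X,\cO_X(mL))$. This is a series with $S_0=k$. Choose
$w>0$ such that $wt\in\ZZ$ and $w(tL-K_X)$ has a nonzero section. Choose $b_0$ such
that $b_0L-cK_X$ has a nonzero section for all $0\le c<w$. Write $q-1=ww'+c$ with
$0\le c<w$, and put $b=ww't+b_0$. Then $bL+(1-q)K_X$ has a nonzero section. It
defines a $q^{-1}$-linear map $\cO_X(-bL)\to\cO_X$, and hence a contraction of $S$
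of defect $b/(q-1)$. For large $q$ this defect is less than $\epsilon p$.

Suppose that $H^1(X,\cO_X(-L))\ne0$. The sheaves $\cO_X(-mL)$ have depth at least
two at closed points, and are twists of finitely many sheaves by powers of one
ample line bundle. So $H^1(X,\cO_X(-mL))=0$ for large $m$, by the
Enriques--Severi--Zariski lemma. There is therefore a power $m\ge1$ of $p$ for
which the Frobenius map
\[
H^1(X,\cO_X(-mL))\to H^1(X,\cO_X(-\rho L)),\qquad\rho:=pm,
\]
has nonzero kernel. Represent a nonzero class in the kernel by a cocycle
$(h_{ij})$ on an affine cover $(U_i)$. Write $h_{ij}^p=g_i-g_j$ with
$g_i\in H^0(U_i,\cO_X(-\rho L))$.

The function $g:=g_1$ is not a $p$-th power, since otherwise the $p$-th roots of
the $g_i$ would trivialize the cocycle. Let $u$ be a discrete valuation with
center in $U_i$. For $s\in S_{m'}$ with $m'>0$, the function $g_i^{m'}s^\rho$ is
regular on $U_i$. Hence $u(g-h_{1i}^p)=u(g_i)\ge\rho\ell(u)$. So $g$ is a Tango
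function of weight $\rho\ge p$. This contradicts Proposition \ref{prop:main}.
\end{proof}

\begin{rem}
Corollary \ref{cor:tame} extends to arbitrary finite groups. Let a finite group
act on $Y$, freely in codimension one, with log canonical quotient, and let
$p>p_0(d)$. For each subgroup $G$ of order $p$, the variety $Y/G$ is a cover of
this quotient which is \'etale in codimension one. It is therefore log canonical
\cite[Cor.~2.43]{Kol13}. If these varieties $Y/G$ admit log resolutions, it
follows that the inertia group of every valuation of $k(Y)/k$ with center on $Y$
has order prime to $p$.
\end{rem}

\end{document}
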